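\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{K\"ahler groups are projective}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:X\to B$ be a holomorphic map, with arbitrary singular fibers, from a compact K\"ahler manifold onto a projective variety. We prove that if the fundamental group of a smooth fiber has virtually abelian image in $\pi_1(X)$, then $\pi_1(X)$ is the fundamental group of a smooth projective variety. The proof shows that the three conditions in Chi Li's K\"ahler criterion for submersions have group-theoretic forms which survive degeneration of the fibers. Together with the recently announced proof of Campana's abelianity conjecture, this solves Kodaira's problem for fundamental groups: every K\"ahler group is a projective group. We also show that the corresponding statement for homomorphisms is false.
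\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $X$ be a compact K\"ahler manifold, and let $f:X\to B$ be a surjective holomorphic map with connected fibers onto a projective variety. All manifolds in this paper are connected. We ask when $\pi_1(X)$ is a \emph{projective group}, that is, the fundamental group of a smooth complex projective variety.

For a submersion of compact complex manifolds, Li \cite[Theorem 1.2]{Li23} proved that the total space is K\"ahler exactly when three conditions hold. The fibers must carry a flat family of K\"ahler classes (Ia), the Leray differential $d_2$ must annihilate this family (Ib), and the base must be K\"ahler (II). This extends work of Blanchard \cite{Bla56} and, for torus fibers, of Nakayama \cite{Nak99}. Li's paper ends with the problem of allowing singular fibers. We will see that at the level of fundamental groups the singular fibers can be removed altogether, and that the three conditions then produce a projective manifold.

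To state their group-theoretic form, let $G$ be a group and $T\subset G$ a normal free abelian subgroup of finite rank. The quotient $\Gamma=G/T$ acts on $T$ by conjugation. Put $T_\bR=T\otimes\bR$, and similarly for $\bQ$ and $\bC$. For a symplectic form $\psi$ on $T_\bR$, let $\fS(\psi)$ be the Siegel space of complex structures $J$ on $T_\bR$ which preserve $\psi$ and satisfy $\psi(v,Jv)>0$ for $v\ne0$. It is a complex manifold, embedded in a Grassmannian of $T_\bC$ by sending $J$ to its $(-i)$-eigenspace. We keep Li's labels, but the condition on the base has to come first.

\medskip\noindent
\textbf{(Condition II)} $\Gamma=\pi_1(Y)$ for a projective manifold $Y$, with universal cover $\wt Y$.

\medskip\noindent
\textbf{(Condition Ia)} There are a $\Gamma$-invariant real symplectic form $\psi$ on $T_\bR$ and a $\Gamma$-equivariant holomorphic map $\wt Y\to\fS(\psi)$.

\medskip\noindent
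\textbf{(Condition Ib)} The inclusion $\iota:T\to T_\bR$ extends to a crossed homomorphism $G\to T_\bR$. Equivalently, $d_2\iota=0$ in $H^2(\Gamma,T_\bR)$ in the Hochschild--Serre spectral sequence.

\medskip
Our main result on fibrations is the following.

\begin{thm}\label{thm-fib}
Let $f:X\to B$ be as above and let $G=\pi_1(X)$. Assume that the image $A\subset G$ of the fundamental group of a general fiber is virtually abelian. Then $A$ has a free abelian subgroup $T$ of finite index, normal in $G$, which satisfies Conditions Ia, Ib and II with $\dim Y=2$.

Consequently $G$ is a projective group. It is the fundamental group of a projective manifold which admits a holomorphic submersion onto $Y$ with abelian varieties as fibers.
\end{thm}

No assumption is made on the singular fibers, and $G$ need not be residually finite.

The motivation is Kodaira's problem. Kodaira showed that every compact K\"ahler surface deforms to a projective one. In higher dimension Voisin constructed compact K\"ahler manifolds that do not have the homotopy type of a projective manifold \cite{Voi04}, even after any smooth bimeromorphic change of model \cite{Voi06}. The problem remained open for the fundamental group: is every \emph{K\"ahler group}, meaning the fundamental group of a compact K\"ahler manifold, projective? This is one of the basic questions about these groups; see \cite{ABCKT,CHL19}.

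Campana, Claudon and Eyssidieux \cite{CCE14} proved that a linear K\"ahler group has a projective subgroup of finite index, and Claudon \cite{Cla18} proved that it is itself projective. Claudon, H\"oring and Lin \cite{CHL19} settled the question for threefolds and for manifolds of algebraic dimension $a(X)=\dim X-1$. We answer it in general.

\begin{thm}\label{thm-main}
The fundamental group of every compact K\"ahler manifold is the fundamental group of a smooth projective surface.
\end{thm}

Theorem \ref{thm-main} follows by applying Theorem \ref{thm-fib} to the algebraic reduction. The hypothesis on the fibers is supplied by Campana's abelianity conjecture, proved in the recent preprint \cite{OAI26}. That preprint is an essential input to Theorem \ref{thm-main}, and it is used nowhere else in this paper. The published cases of the conjecture give the following, which contains the results on fundamental groups just quoted.

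\begin{cor}\label{cor-pub}
Independently of \cite{OAI26}, the fundamental group of a compact K\"ahler manifold $X$ is projective if $a(X)\ge\dim X-3$, or if it is linear. In particular it is projective for every fourfold with a nonconstant meromorphic function.
\end{cor}

Theorem \ref{thm-main} cannot be made functorial, even for a single map.

\begin{prop}\label{prop-hom}
There is a holomorphic map of compact K\"ahler manifolds whose induced homomorphism of fundamental groups is not isomorphic to one induced by a holomorphic map of projective manifolds.
\end{prop}

The paper is organized as follows. Section \ref{sec-prelim} recalls Serre's construction of projective manifolds from group actions, treats finite extensions, and proves a residue lemma by means of the $D'D''$-lemma with coefficients. Section \ref{sec-proof} shows that the three conditions imply projectivity, and then verifies them in five steps. The first of these two parts is a form of known results on smooth torus fibrations; the verification is the main contribution (see Remark \ref{rem-compare}). Section \ref{sec-app} contains the applications to K\"ahler groups.

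\section{Preliminaries}\label{sec-prelim}

\subsection{Serre's construction}

Groups are discrete and act holomorphically. A \emph{proper} action is a properly discontinuous one, with finite stabilizers allowed. Its quotient is a complex space. The word ``surface'' means a smooth surface.

We will use the following descent principle twice.
\begin{quote}
$(*)$ Let $\Lambda$ act properly on complex spaces $P$ and $W$, with $W/\Lambda$ projective. If $P\to W$ is a proper equivariant map with an equivariant relatively ample line bundle, then $P/\Lambda$ is projective.
\end{quote}
Indeed, the stabilizers have bounded order because the quotients are compact. So a power of the line bundle descends to $P/\Lambda$. It is ample on the fibers of $P/\Lambda\to W/\Lambda$, since these are finite quotients of the fibers of $P\to W$.

The next lemma is the familiar orbifold version of Serre's argument for finite groups \cite{Ser58}.

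\begin{lem}\label{lem-serre}
Let $\Lambda$ act properly on a simply connected complex manifold $W$, with $W/\Lambda$ projective. Suppose that $W$ carries an equivariant holomorphic vector bundle $\cE$ such that the stabilizer of each point $w$ acts faithfully on $\cE_w$. Then there are a projective surface $Y$ with $\pi_1(Y)=\Lambda$ and a $\Lambda$-equivariant holomorphic map $\wt Y\to W$.
\end{lem}

\begin{proof}
Let $P\to W$ be the bundle of lines in $(\cE\oplus\cO_W)^{\oplus4}$. Then $P$ is simply connected of dimension at least $3$, and $P/\Lambda$ is projective by $(*)$.

An element $\lambda\ne1$ fixing $w$ has at least two distinct eigenvalues on $\cE_w\oplus\bC$. Hence each of its eigenspaces in the fourfold sum has codimension at least $4$. The analytic set $\Sigma\subset P$ of points with nontrivial stabilizer therefore has codimension at least $4$. It follows that $P\setminus\Sigma$ is simply connected, and that $(P\setminus\Sigma)/\Lambda$ is a smooth quasi-projective variety with fundamental group $\Lambda$.

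A general two-dimensional linear section $Y$ of $P/\Lambda$ misses $\Sigma/\Lambda$, so it is a smooth projective surface. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM88}, a general linear section of dimension at least two is connected and has the same fundamental group as the variety. Thus $\pi_1(Y)=\Lambda$, and the preimage of $Y$ in $P$ is $\wt Y$. Now project it to $W$.
\end{proof}

\subsection{Finite extensions}

A finite normal subgroup need not be detected by any finite quotient, so it cannot in general be removed by passing to a finite cover. We deal with it using the Brauer group.

By Grothendieck \cite[Corollaire 2.2]{Gro68}, every class in $H^2_{\text{\'et}}(S,\mathbb{G}_m)$ of a projective surface $S$ comes from an Azumaya algebra. Since \'etale and ordinary cohomology agree for finite coefficients, this has the following consequence. Let $(\zeta_{ijk})$ be a \v Cech $2$-cocycle on $S$ with values in a finite group of roots of unity. After refining the cover $(S_i)$, there are holomorphic bundles $\cE_i$ of positive rank on $S_i$ and isomorphisms $g_{ij}:\cE_j\to\cE_i$ on the overlaps with
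\begin{equation}\label{eq-twist}
g_{ij}g_{jk}g_{ki}=\zeta_{ijk}\cdot\mathrm{id}.
\end{equation}

\begin{lem}\label{lem-finite}
Let $Y_1$ be a projective surface and let $\Gamma\to\pi_1(Y_1)$ be a surjection with finite kernel $K$. Then there are a projective surface $Y$ with $\pi_1(Y)=\Gamma$ and a $\Gamma$-equivariant holomorphic map $\wt Y\to\wt Y_1$.
\end{lem}

\begin{proof}
The group $\Gamma$ acts properly on $\wt Y_1$, and every stabilizer equals $K$. By Lemma \ref{lem-serre}, it suffices to find an equivariant bundle on whose fibers $K$ acts faithfully.

Let $\Gamma_0$ be the centralizer of $K$. It is a normal subgroup of finite index, and $Z=\Gamma_0\cap K$ is central in $\Gamma_0$. The group $\Gamma_0/Z$ acts freely on $\wt Y_1$, and the quotient $S$ is a projective surface.

Choose local sections $\sigma_i:S_i\to\wt Y_1$ over a good cover of $S$. Choose $\gamma_{ij}\in\Gamma_0$ with $\sigma_i=\gamma_{ij}\sigma_j$, $\gamma_{ii}=1$ and $\gamma_{ji}=\gamma_{ij}^{-1}$. Then $z_{ijk}=\gamma_{ij}\gamma_{jk}\gamma_{ki}$ is a cocycle with values in $Z$. Let $\chi$ be a character of $Z$. Data \eqref{eq-twist} for $\zeta_{ijk}=\chi(z_{ijk})$ are the same thing as a $\Gamma_0$-equivariant bundle $\cE_\chi$ on $\wt Y_1$ on which $Z$ acts through $\chi$: one has $\cE_i=\sigma_i^*\cE_\chi$, and $g_{ij}$ is the action of $\gamma_{ij}$. So such a bundle of positive rank exists for every $\chi$.

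Put $\cE_0=\bigoplus_\chi\cE_\chi$, and let $\cE=\bigoplus_{\gamma\in\Gamma/\Gamma_0}\gamma_*\cE_0$ be the induced $\Gamma$-equivariant bundle. An element of $K\setminus Z$ permutes the summands nontrivially. An element of $Z\setminus\{1\}$ acts nontrivially on every fiber of $\cE_0$. Hence $K$ acts faithfully on the fibers of $\cE$.
\end{proof}

\subsection{Hodge theory with coefficients}

The criterion of \cite{Li23} rests on Deligne's K\"ahler identities for variations of Hodge structure. We need their extension to semisimple local systems.

\begin{thm}[Corlette \cite{Cor88}, Simpson {\cite[\S\S1--2]{Sim92}}]\label{thm-CS}
Let $L$ be a semisimple complex local system on a compact K\"ahler manifold, with flat connection $D$. Then $L$ has a pluriharmonic metric. This metric determines a decomposition $D=D'+D''$ into anticommuting operators of square zero which satisfy the K\"ahler identities. In particular
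\[
\square_D=2\square_{D'}=2\square_{D''},\qquad D'^*D''+D''D'^*=0 .
\]
The restriction to a closed complex submanifold is again pluriharmonic, and restriction of forms commutes with $D'$ and $D''$.
\end{thm}

We record three consequences.
\begin{enumerate}
\item[(a)] A flat section is harmonic, so it is annihilated by $D'$ and $D''$.
\item[(b)] A $D$-closed, $D''$-exact form has zero harmonic part, so it is $D$-exact.
\item[(c)] Let $R$ be an $L$-valued current which is $D$-exact and is annihilated by $D'$ and $D''$. Then $R=D'D''u$ for a current $u$ which is smooth outside the support of $R$.
\end{enumerate}
For (c), let $\mathsf G$ be the Green operator of $\square_{D'}$. Then $R=D'D'^*\mathsf GR=D''D''^*\mathsf GR$, so we may take $u=-D'^*D''^*\mathsf G^2R$. Elliptic regularity gives the smoothness.

The following lemma is a degree one case, with coefficients, of the weight argument behind Deligne's invariant cycle theorem \cite[\S4.1]{Del71}. We give a direct proof.

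\begin{lem}\label{lem-res}
Let $E=\bigcup E_i$ be a simple normal crossing divisor in a compact K\"ahler manifold $X$. Let $F\subset X\setminus E$ be a compact complex submanifold and $L$ a semisimple local system on $X$. Then $H^1(X,L)$ and $H^1(X\setminus E,L)$ have the same image in $H^1(F,L)$.
\end{lem}

\begin{proof}
Consider the exact sequence of cohomology with supports
\[
H^1(X,L)\to H^1(X\setminus E,L)\xrightarrow{\ \mathrm{res}\ }\bigoplus_iH^0(E_i,L)\to H^2(X,L).
\]
The residue along $E_i$ is the period over a small meridian. The last map sends $(r_i)$ to the class of the current $\sum r_i[E_i]$.

Let $s\in H^1(X\setminus E,L)$ have residues $r_i$. Then $R=\sum r_i[E_i]$ is $D$-exact. Applying (a) on each $E_i$ gives $D'r_i=D''r_i=0$, and hence $D'R=D''R=0$. By (c), we have $R=D'D''u$ for a current $u$ of degree zero which is smooth on $X\setminus E$.

The current $t=D''u$ satisfies $Dt=R$. So it restricts to a smooth closed $1$-form on $X\setminus E$, and by Stokes' theorem its residues are the $r_i$. Therefore $s-[t]$ extends to $X$. On the other hand, $t|_F=D''(u|_F)$ is $D$-exact by (b). Thus $s-[t]$ and $s$ have the same restriction to $F$.
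\end{proof}

We also need the semisimplicity theorem.

\begin{thm}[Schmid {\cite[\S7]{Sch73}}, Deligne {\cite[1.11--1.13]{Del87}}]\label{thm-ss}
Let $\bV$ be the complex local system underlying a polarized real variation of Hodge structure on a Zariski open subset of a compact K\"ahler manifold. Then $\bV$ is semisimple, and each of its isotypic components is compatible with the Hodge decomposition at every point.
\end{thm}

\section{Proof of main results}\label{sec-proof}

We first show that the three conditions are sufficient for projectivity. Note that the form $\psi$ in Condition Ia is not assumed to be rational.

\begin{prop}\label{prop-crit}
If $(G,T)$ satisfies Conditions Ia, Ib and II, then $G=\pi_1(M)$ for a projective manifold $M$ admitting a holomorphic submersion onto $Y$ with abelian varieties as fibers.
\end{prop}

\begin{proof}
Write $y\mapsto J_y$ for the map in Condition Ia. We begin by making the data rational.

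The space of $\Gamma$-invariant alternating forms on $T_\bR$ is defined over $\bQ$. So it contains a rational form $\psi'$ arbitrarily close to $\psi$. Write $\psi'(v,w)=\psi(Sv,w)$. The operator $S$ is close to the identity, commutes with $\Gamma$, and is self-adjoint for $\psi$. The same holds for its square root $h$, defined by the binomial series. Hence $\psi'(v,w)=\psi(hv,hw)$, and $y\mapsto h^{-1}J_yh$ is an equivariant holomorphic map to $\fS(\psi')$. We may therefore assume that $\psi$ is rational.

Next, compose the crossed homomorphism of Condition Ib with a $\bQ$-linear projection $\bR\to\bQ$. This gives a crossed homomorphism $c:G\to T_\bQ$ with $c(t)=t$ for $t\in T$. Since $G$ is finitely generated, $c(G)\subset\frac1NT$ for some integer $N$.

The $(-i)$-eigenspaces of the $J_y$ form a holomorphic subbundle of $\wt Y\times T_\bC$. The quotient bundle is diffeomorphic to $\wt Y\times T_\bR$, and we give this product the resulting complex structure. The constant sections are holomorphic. So the complex structure at $(y,v)$ is the direct sum of the complex structure of $\wt Y$ and $J_y$. Let $G$ act by
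\[
g\cdot(y,v)=(\bar gy,\ \bar gv+c(g)),\qquad \bar g=gT\in\Gamma .
\]
This action is holomorphic, free and proper. Its quotient $M$ is a compact complex manifold with $\pi_1(M)=G$, and $M\to Y$ is a submersion with complex tori as fibers.

Regard $\psi$ as a constant $2$-form on $\wt Y\times T_\bR$. It is closed, of type $(1,1)$, positive on the fibers and zero on the horizontal directions. Let $\omega_Y$ be a K\"ahler form on $Y$ with rational class. Then $\psi+\omega_Y$ is a K\"ahler form. It descends to $M$, and also to
\[
M'=(\wt Y\times T_\bR)/(\tfrac1NT\rtimes\Gamma),
\]
of which $M$ is a finite cover.

It remains to see that $[\psi]\in H^2(M',\bR)$ is rational. Fiberwise multiplication by $2$ acts on the Leray term $H^p(Y,R^q)$ of $M'\to Y$ as $2^q$. Hence its eigenspace in $H^2(M',\bQ)$ for the eigenvalue $4$ injects into the cohomology of a fiber. The class $[\psi]$ lies in the real span of this eigenspace and is rational on a fiber, so it is rational. By Kodaira's embedding theorem, $M$ is projective.
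\end{proof}

We now prove Theorem \ref{thm-fib}. By Proposition \ref{prop-crit}, we only have to find $T$ and verify the three conditions.

Modifying $B$ and $X$ by Hironaka's theorem, we may assume the following. The variety $B$ is smooth, $f$ is a submersion over the complement $B^\circ$ of a simple normal crossing divisor $\Delta$, and $E=f^{-1}(\Delta)$ has simple normal crossings. The modifications are projective, so $X$ remains K\"ahler, and they change neither $G$ nor the general fiber. Put $X^\circ=X\setminus E$. Fix a K\"ahler form $\omega$ on $X$ and a fiber $F\subset X^\circ$, and let $d=\dim F$.

The image of $\pi_1(F)$ is normal in $\pi_1(X^\circ)$, and $\pi_1(X^\circ)$ surjects onto $G$. So $A$ is normal in $G$. Being finitely generated and virtually abelian, $A$ has a free abelian subgroup of some finite index $k$. Let $T$ be the intersection of the finitely many subgroups of index $k$ in $A$. It is free abelian, of finite index in $A$, and characteristic in $A$, hence normal in $G$. Set
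\[
\Gamma=G/T,\qquad K=A/T .
\]
Thus $K$ is a finite normal subgroup of $\Gamma$. Let $\wh X\to X$ be the Galois cover with group $\Gamma$, so that $\pi_1(\wh X)=T$. It is in general noncompact.

\begin{itemize}
\item \textbf{(Step 1: Finiteness near the singular fibers)}
Let $O\subset B$ be a coordinate polydisc in which $\Delta=\{z_1\cdots z_l=0\}$, where $l\ge0$. We claim that the image $H$ of $\pi_1(f^{-1}(O))$ in $\Gamma$ is finite.

The group $\pi_1(f^{-1}(O\setminus\Delta))$ surjects onto $\pi_1(f^{-1}(O))$. By the homotopy sequence of the fiber bundle over $O\setminus\Delta$, the group $H$ contains $K$, and $H/K$ is a quotient of $\pi_1(O\setminus\Delta)=\bZ^l$.

For each $j$, some component of the divisor $f^{-1}(\{z_j=0\})$ dominates $\{z_j=0\}$. A small loop around a general point of this component is contractible in $f^{-1}(O)$. Its image in $\bZ^l$ is a positive multiple of the $j$-th generator. So every generator has finite order in $H/K$, and the claim follows.

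\item \textbf{(Step 2: Construction of an equivariant base)}
By Step 1, each component of the preimage of $O$ in $\wh X$ is a finite cover of $f^{-1}(O)$. In particular it is proper over $O$. The Stein factorizations of these components glue to a factorization
\[
\wh X\longrightarrow W_0\longrightarrow B .
\]
Here $W_0$ is a connected normal complex space whose points are the connected components of the fibers of $\wh X\to B$. The first map is proper with connected fibers. The group $\Gamma$ acts properly on $W_0$, because it permutes the components over $O$ with finite stabilizers. Since the fibers of $f$ are connected and $B$ is normal, $W_0/\Gamma=B$.

Let $W^\circ\subset W_0$ be the preimage of $B^\circ$. Every point of $W^\circ$ has stabilizer $K$, and $W^\circ\to B^\circ$ is a covering with group $\Gamma/K$. Let $\wh X^\circ\subset\wh X$ be the preimage of $X^\circ$. The map
\[
p:\wh X^\circ\longrightarrow W^\circ
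\]
is a proper submersion whose fibers $\wh F_w$ are connected $K$-covers of fibers of $f$. Since $T\subset A$,
\begin{equation}\label{eq-onto}
\pi_1(\wh F_w)\longrightarrow\pi_1(\wh X)=T\quad\text{is surjective.}
\end{equation}

Let $W\to W_0$ be the canonical resolution of \cite{BM97}. It is an isomorphism over $W^\circ$. It commutes with local isomorphisms, so $\Gamma$ acts properly on $W$. As the action on $W_0$ is cocompact, $W$ is obtained by finitely many blow-ups with invariant centers. By $(*)$, the quotient $W/\Gamma$ is projective.

We claim that $W$ is simply connected. The meromorphic map $\wh X\dashrightarrow W$ is holomorphic outside an analytic set of codimension at least two. It therefore induces a homomorphism $T\to\pi_1(W)$. This is surjective, because both maps in $\pi_1(\wh X^\circ)\to\pi_1(W^\circ)\to\pi_1(W)$ are surjective. It is trivial by \eqref{eq-onto}, because $\wh F_w$ is mapped to a point. This proves the claim.

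\item \textbf{(Step 3: Verification of Condition II)}
The group $\Gamma/K$ acts effectively on $W$. A finite group acting effectively with a fixed point acts faithfully on the tangent space at that point. So Lemma \ref{lem-serre} applies to $\Gamma/K$ and the tangent bundle of $W$. It gives a projective surface $Y_1$ with $\pi_1(Y_1)=\Gamma/K$ and an equivariant holomorphic map $\wt Y_1\to W$.

Lemma \ref{lem-finite} then gives a projective surface $Y$ with $\pi_1(Y)=\Gamma$, together with a $\Gamma$-equivariant holomorphic map
\begin{equation}\label{eq-YW}
\wt Y\longrightarrow W .
\end{equation}
If $T=0$ the proof is complete. From now on assume $T\ne0$, so that $d\ge1$.

\item \textbf{(Step 4: Verification of Condition Ib)}
Let $L$ be a finite-dimensional semisimple complex representation of $\Gamma$, viewed as a local system on $X$. We first show that
\begin{equation}\label{eq-inv}
H^1(X,L)\longrightarrow H^0(B^\circ,R^1f_*L)\quad\text{is surjective.}
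\end{equation}
The Leray spectral sequence over $B^\circ$ gives an exact sequence
\[
H^1(X^\circ,L)\to H^0(B^\circ,R^1f_*L)\xrightarrow{\ d_2\ }H^2(B^\circ,f_*L)\to H^2(X^\circ,L).
\]
On $X^\circ$ we have $f^*f_*L=L^K$. Averaging over $K$ is a $\Gamma$-equivariant projection $e:L\to L^K$. The map
\[
\alpha\longmapsto\Big(\int_F\omega^d\Big)^{-1}\int_{X^\circ/B^\circ}e(\alpha)\wedge\omega^d
\]
is a left inverse to the last arrow of the sequence. Hence $d_2=0$, as in Blanchard's argument, and every flat section of $R^1f_*L$ comes from $H^1(X^\circ,L)$. A flat section is determined by its value in $H^1(F,L)$. So Lemma \ref{lem-res} proves \eqref{eq-inv}.

Next we interpret \eqref{eq-inv} in terms of $T$. The local system $R^1p_*\bC$ on $W^\circ$ underlies a $\Gamma$-equivariant real variation of Hodge structure of weight one. It is polarized by
\begin{equation}\label{eq-pol}
Q(a,b)=\int_{\wh F_w}a\wedge b\wedge\omega^{d-1}.
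\end{equation}
Its pullback to $\wh X^\circ$ descends to a polarized variation $\bV$ on $X^\circ$.

Put $U=\Hom(T,\bC)=H^1(\wh X,\bC)$. By \eqref{eq-onto}, the restriction $U\to H^1(\wh F_w,\bC)$ is injective. So the $\Gamma$-module $U$ defines a local subsystem of $\bV$. By Theorem \ref{thm-ss}, $\bV$ is semisimple. Hence $U$ and its dual $T_\bC$ are semisimple $\Gamma$-modules.

The pullback of $R^1f_*L$ to $W^\circ$ is $(R^1p_*\bC\otimes L)^K$. Taking $\Gamma$-invariant sections, and using that $p$ has connected fibers, we obtain
\[
H^0(B^\circ,R^1f_*L)=H^0(W^\circ,R^1p_*\bC\otimes L)^\Gamma=H^0(X^\circ,\bV\otimes L).
\]
Restriction to the fibers $\wh F_w$ factors through $\wh X$. So the map \eqref{eq-inv} is the composite
\begin{equation}\label{eq-factor}
H^1(G,L)\longrightarrow\Hom_\Gamma(T,L)=(U\otimes L)^\Gamma\hookrightarrow H^0(X^\circ,\bV\otimes L).
\end{equation}
Since the composite is surjective, the first arrow is surjective and the inclusion is an equality.

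Take $L=T_\bC$. Then the inclusion $T\to T_\bC$ is the restriction of a class in $H^1(G,T_\bC)$. Coboundaries vanish on $T$, so any cocycle in this class extends the inclusion. Its real part is the crossed homomorphism required by Condition Ib.

\item \textbf{(Step 5: Verification of Condition Ia)}
Let $S$ be an irreducible summand of $U$, and take $L=S^*$ in \eqref{eq-factor}. We find that every morphism of local systems $S\to\bV$ on $X^\circ$ has its image in $U$. Thus $U$ is a sum of isotypic components of $\bV$. By Theorem \ref{thm-ss}, $U$ is a Hodge substructure of $H^1(\wh F_w,\bC)$ for every $w\in W^\circ$.

The form \eqref{eq-pol} restricts to a polarization of this substructure. The restricted form is independent of $w$, because the fibers $\wh F_w$ are homologous. It is $\Gamma$-invariant, because $\omega$ is pulled back from $X$.

Dualizing, we obtain a $\Gamma$-invariant symplectic form $\psi$ on $T_\bR$ and complex structures $J_w\in\fS(\psi)$. The $(-i)$-eigenspace of $J_w$ is the annihilator of $U\cap H^{1,0}(\wh F_w)$, which varies holomorphically with $w$. So $w\mapsto J_w$ is an equivariant holomorphic map $W^\circ\to\fS(\psi)$.

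The Siegel space is biholomorphic to the domain of complex symmetric matrices of operator norm less than $1$. By Riemann's extension theorem, our map extends holomorphically to $W$ with values in the closure of this domain. Its norm is a plurisubharmonic function on $W$ which is at most $1$, and is less than $1$ on $W^\circ$. By the maximum principle it is less than $1$ everywhere. The extended map $W\to\fS(\psi)$ is equivariant by continuity. Composing it with \eqref{eq-YW} gives Condition Ia.
\end{itemize}

This completes the proof of Theorem \ref{thm-fib}. \qed

\begin{rem}\label{rem-compare}
Proposition \ref{prop-crit} is a group-theoretic form of the results on smooth torus fibrations in \cite{Nak99,Cla18,CHL19}. Contracting the compact fibers in a covering space, as in Step 2, is the idea of the Shafarevich map of Campana \cite{Cam94} and Koll\'ar \cite{Kol93}. Koll\'ar also showed that abelian fibrations with large fundamental group become smooth, birationally and after a finite \'etale cover.

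In \cite{CCE14,Cla18}, linearity provides a finite cover which is bimeromorphic to a smooth torus fibration. In \cite{CHL19}, an elliptic fibration is deformed together with its singular fibers. Here $X$ is not deformed and no finite cover of it is chosen. Steps 1--3 replace the base, and Steps 4--5 show that the Hodge structure and the vanishing of $d_2$ pass to the part of the fiber group that survives in $\pi_1(X)$.
\end{rem}

\section{An application to K\"ahler groups}\label{sec-app}

Following Campana \cite{Cam04}, a compact K\"ahler manifold $F$ is \emph{special} if, for every $p>0$, no rank one coherent subsheaf of $\Omega^p_F$ has Iitaka dimension $p$. This is a bimeromorphic invariant. We use three results about special manifolds.

\begin{thm}\label{thm-special}
\begin{enumerate}
\item \textup{(\cite[Theorem 2.39]{Cam04})} A very general fiber of the algebraic reduction of a compact K\"ahler manifold is special.
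\item \textup{(\cite{OAI26})} The fundamental group of a special compact K\"ahler manifold is virtually abelian.
\item \textup{(\cite{CC14}, \cite[Theorem 7.8]{Cam04})} Statement 2 holds in dimension at most three. In every dimension, each complex linear representation of the fundamental group of a special compact K\"ahler manifold has virtually abelian image.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-pub}]
Let $X$ be a compact K\"ahler manifold. Blowing up smooth centers preserves both the K\"ahler property and the fundamental group. So we may assume that the algebraic reduction is a holomorphic map $f:X\to B$ with connected fibers, where $B$ is projective of dimension $a(X)$. The case where $B$ is a point is allowed.

A very general fiber $F$ is smooth and special. By statement 2 of Theorem \ref{thm-special}, the image of $\pi_1(F)$ in $\pi_1(X)$ is virtually abelian. Theorem \ref{thm-fib} gives a projective manifold $M$ of dimension at least two with $\pi_1(M)\cong\pi_1(X)$. By the Lefschetz theorem, a general two-dimensional linear section of $M$ has the same fundamental group. This proves Theorem \ref{thm-main}.

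If $a(X)\ge\dim X-3$, then $\dim F\le3$. If $\pi_1(X)$ is linear, then $\pi_1(F)\to\pi_1(X)$ is a linear representation. In both cases statement 3 can be used in place of statement 2. This proves Corollary \ref{cor-pub}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-hom}]
We use the tori of Voisin \cite[\S1]{Voi04}. There is a complex torus $C=N_\bR/N$ with an endomorphism $\varphi$ such that no complex structure on $N_\bR$ commuting with $\varphi$ makes $N_\bR/N$ an abelian variety.

Let $H$ be the dihedral group of order $8$. It acts on $C\times C$ through the generators $(x,y)\mapsto(x,-y)$ and $(x,y)\mapsto(y,x)$. By Lemma \ref{lem-finite}, $H$ acts freely on a simply connected projective surface $S$. Then $X'=(C\times C\times S)/H$ is a compact K\"ahler manifold, and $\pi_1(X')=(N\oplus N)\rtimes H$. Fix $s\in S$ and consider
\[
C\longrightarrow X',\qquad x\longmapsto[x,\varphi(x),s].
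\]
On fundamental groups, this map embeds $N$ as the graph of $\varphi$ in $N\oplus N$.

Suppose that a holomorphic map $M\to M'$ of projective manifolds induces an isomorphic homomorphism. It lifts to the $H$-cover $M''\to M'$ with $\pi_1(M'')=N\oplus N$. The complex structure of the Albanese variety of $M''$ is an operator on $N_\bR\oplus N_\bR$ which commutes with $H$. It therefore has the form $J\oplus J$.

The image of $H_1(M,\bR)$ is a complex subspace. This image is the graph of $\varphi$, so $J$ commutes with $\varphi$. But $(N_\bR/N,J)$ is a subtorus of the abelian variety $\mathrm{Alb}(M'')$. This contradicts the choice of $\varphi$.
\end{proof}

We close with a question that the method leaves open.

\medskip\noindent
\textbf{Problem:} Is the fundamental group of a Zariski open subset of a compact K\"ahler manifold always the fundamental group of a smooth quasi-projective variety? In that setting the boundary meridians may have infinite order, so Step 1 fails. The variation in Step 5 is also mixed, and one expects Zucker's Hodge theory with degenerating coefficients \cite{Zuc79} to be needed.

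\end{document}
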